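\documentclass{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\ov}{\overline}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}

\begin{document}

\title[Simultaneous nonvanishing on $\GL(4)\times\GL(2)$]{Simultaneous nonvanishing of two $\GL(4)\times\GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1$ and $\pi_2$ be any two Hecke-Maass cusp forms for $\SL(4,\Z)$. We show that for almost every prime $q$ there is a holomorphic newform $f$ for $\Gamma_1(q)$, of a fixed large odd weight, for which $L(\thalf,\pi_1\times f)$ and $L(\thalf,\pi_2\times f)$ are both non-zero. This follows from an unconditional asymptotic formula, with a power saving, for the mixed second moment.
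\end{abstract}
\maketitle

\section{Introduction}

Given two automorphic forms, one expects to find a twist of low rank which makes both of their central $L$-values non-zero. The problem becomes harder as the degrees of the forms grow in comparison with the rank of the twist. For twists by Dirichlet characters, two forms on $\GL(2)$ are treated by Blomer and Mili\'cevi\'c \cite{blomil}, forms on $\GL(3)$ and $\GL(1)$ by Li, Li and Lin \cite{lll}, and forms on $\GL(3)$, $\GL(2)$ and $\GL(1)$ together by Sharma \cite{sharma}. For twists by $\GL(2)$ forms, Khan \cite{khan} dealt with the degrees $3$ and $1$, and Jana and Nunes \cite{jannun} extended this to the degrees $n+1$ and $n-1$ with twists on $\GL(n)$. Even a single cusp form on $\GL(4)$ is delicate. Non-vanishing twists were found on $\GL(2)$, for self-dual forms, by Blomer, Li and Miller \cite{blm}, and on $\GL(1)$ by Radziwi{\l}{\l} and Yang \cite{radyan}. Both arguments succeed by a power of a logarithm.

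In this paper we take two cusp forms on $\GL(4)$ and twist them by the newforms for $\Gamma_1(q)$. Iwaniec and Li \cite{iwali} discovered that the Hecke eigenvalues in this family are far from being perfectly orthogonal. In spite of this, Chandee and Li evaluated the sixth moment of $L(s,f)$ with a short average on the critical line \cite{cl6}, and proved a Lindel\"of bound for the eighth moment \cite{cl8}. For a cusp form on $\GL(4)$ they proved a Lindel\"of bound for the second moment in the analogous family of special points \cite{clsp}. Simultaneous non-vanishing requires more than an upper bound, and since the expected main term is a constant, it requires an error term which tends to zero.

Let $k$ be odd, let $q$ be a prime, and let $\mathcal{H}(q)$ be the set of newforms of weight $k$ for $\Gamma_1(q)$. Write $\lambda_f(n)$ for the normalized Hecke eigenvalues of $f$ and $\chi_f$ for its nebentypus. We use the harmonic average
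\begin{align}
\E_q[z_f]=\frac{2}{q-1}\sum_{f\in\mathcal{H}(q)}\omega_f z_f,\qquad \omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle_{\Gamma_0(q)}}.
\end{align}
For a Hecke-Maass cusp form $\pi_i$ for $\SL(4,\Z)$ we have
\begin{align}
\label{rs} L(s,\pi_i\times f)=\sum_{n,l\ge1}\frac{A_i(n,l)\lambda_f(n)\chi_f(l)}{(nl^2)^s},
\end{align}
where the $A_i(n,l)$ are Fourier coefficients of $\pi_i$. Put
\begin{align}
D(s)=\sum_{n,l\ge1}\frac{A_1(n,l)\ov{A_2(n,l)}}{(nl^2)^s}.
\end{align}
We shall see that $D(s)$ is holomorphic for $\Re(s)\ge 19/20$, apart from a simple pole at $s=1$, with residue $\rho>0$, when $\pi_1=\pi_2$. Our main result is this.

\begin{thm}\label{mainthm}
There are absolute constants $k_0,\eta>0$ with the following property. Let $\pi_1,\pi_2$ be Hecke-Maass cusp forms for $\SL(4,\Z)$ and let $k\ge k_0$ be odd. Then
\begin{align}
\label{thmline} \sum_{\substack{Q<q\le 2Q\\ q\text{ prime}}}\Big|\E_q\Big[L(\thalf,\pi_1\times f)\ov{L(\thalf,\pi_2\times f)}\Big]-\mathcal{M}(q)\Big|\ll Q^{1-\eta},
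\end{align}
where $\mathcal{M}(q)=D(1)+\omega\ov{D(1)}$ if $\pi_1\ne\pi_2$, and $\mathcal{M}(q)=4\rho\log q+\rho'$ if $\pi_1=\pi_2$. The constant $\omega$, of modulus one, is defined in Lemma \ref{afe}. It, $\rho'$ and the implied constant depend only on $\pi_1$, $\pi_2$ and $k$.
\end{thm}

\noindent We do not know that $\mathcal{M}(q)$ is non-zero for every pair. However, we prove the theorem with additional Hecke eigenvalues in the average, and these can always be chosen so that the main term survives. This gives
\begin{cor}\label{maincor}
Fix Hecke-Maass cusp forms $\pi_1,\pi_2$ for $\SL(4,\Z)$ and an odd $k\ge k_0$. For all but $O(Q^{1-\eta})$ primes $q\le Q$, there is a newform $f$ of weight $k$ for $\Gamma_1(q)$ with $L(\thalf,\pi_1\times f)L(\thalf,\pi_2\times f)\ne0$.
\end{cor}
\noindent Neither self-duality nor the Ramanujan conjecture is assumed. We take $k$ large in order to truncate various sums cheaply, and we have not tried to optimize $\eta$. The average over $q$ is essential to the proof.

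As in \cite{blomil} and \cite{daskhan}, conjugating one of the two factors cancels root numbers in the approximate functional equation. The terms of comparable lengths are then written as correlations of two functions on a lattice in $\R^2$. Trivial estimation gives these the same size as the main term. Any failure to do better would force a Fourier transform to concentrate near a line, and we exclude this by passing to a slightly smaller level, where the concentration would make a second moment too large. As in the sixth moment of Dirichlet $L$-functions \cite{clmr}, the very unbalanced terms need a second use of the functional equation, which brings back a root number. We treat them by Cauchy's inequality with the sum over $q$ inside, as Luo \cite{luo} does for characters, and by Rankin-Selberg duality, as in \cite{dukkow}. This leads to bilinear forms with Kloosterman sums of square-root length, for which we quote Blomer and Pascadi \cite{blopas}.

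\section{Preliminaries}

Throughout, $\epsilon>0$ is arbitrarily small, while $C$ and $\eta$ are positive absolute constants, large and small respectively. All three may change from line to line. Implied constants may depend on $\epsilon$, $k$, the forms $\pi_i$ and the twists $P_i$ introduced below. In any sum over $n$ and $l$ we write $m=nl^2$, and for a finitely supported array $c(n,l)$ we write
\begin{align}
c[f]=\sum_{n,l}c(n,l)\lambda_f(n)\chi_f(l).
\end{align}

Since $k$ is odd, $\chi_f$ is odd and hence primitive. We have $\omega_f\ll q^{-1+\epsilon}$ and $|\lambda_f(q)|=1$, and the root number $\varepsilon_f$ of $f$ is a constant multiple of $\tau(\chi_f)\ov{\lambda_f(q)}/\sqrt q$. Petersson's formula reads
\begin{align}
\label{pet} \sum_{\chi_f=\chi}\omega_f\ov{\lambda_f(n)}\lambda_f(n')=\delta_{n,n'}+2\pi i^{-k}\sum_{c\ge1}\frac{S_\chi(n,n';qc)}{qc}J_{k-1}\Big(\frac{4\pi\sqrt{nn'}}{qc}\Big),
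\end{align}
where $S_\chi(n,n';c)=\summ_{a \bmod c}\chi(a)e((na+n'\ov a)/c)$. For these facts see \cite{iwaniec}. The function $L(s,\pi_i\times f)$ is entire, with conductor $q^4$ and root number $\varepsilon_f^4$, and its gamma factor $L_{i,\infty}(s)$ depends only on $\pi_i$ and $k$.

\subsection{The approximate functional equation}

Write $a_i(m)$ for the Dirichlet coefficients of $L(s,\pi_i\times f)$. The product of $L(s,\pi_1\times f)$ and the dual of $L(s,\pi_2\times f)$ has root number $1$, so \cite[Theorem 5.3]{iwakow} gives the following.

\begin{lem}\label{afe}
Put $\gamma(s)=L_{1,\infty}(\thalf+s)\ov{L_{2,\infty}(\thalf+\ov s)}$ and $\omega=\ov{\gamma(0)}/\gamma(0)$. Then $L(\thalf,\pi_1\times f)\ov{L(\thalf,\pi_2\times f)}=Y_f+\omega\ov{Y_f}$, where
\begin{align}
Y_f=\frac1{2\pi i}\int_{(2)}\sum_{m_1,m_2\ge1}\frac{a_1(m_1)\ov{a_2(m_2)}}{(m_1m_2)^{1/2+s}}\,q^{4s}e^{s^2}\frac{\gamma(s)}{\gamma(0)}\frac{ds}{s}.
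\end{align}
The terms with $m_1m_2>q^{4+\epsilon}$ are negligible.
\end{lem}

\subsection{Coefficients on $\GL(4)$}

Let $\pi$ be one of $\pi_1,\pi_2$. By a \emph{twist} we mean a function $P(f)=\lambda_f(a)\chi_f(b)$ with $a,b$ fixed positive integers. Let $h_j$ be the complete symmetric polynomials in the Satake parameters of $\pi$ at $p$, with $h_j=0$ for $j<0$, and let $p^{\mu_1}\|ab$ and $p^{\mu_2}\|b$. Define $A(n,l)$ to be the product over all primes $p$ of
\begin{align}
\label{jt} h_{i+j-\mu_1}h_{j-\mu_2}-h_{i+j+1-\mu_2}h_{j-1-\mu_1},\qquad p^i\|n,\quad p^j\|l.
\end{align}
This is a skew Schur polynomial, so Cauchy's identity gives
\begin{align}
\label{twisted} \sum_{n,l}A(n,l)\lambda_f(n)\chi_f(l)m^{-s}=(ab^2)^{-s}P(f)L(s,\pi\times f).
\end{align}
For $P=1$ we recover the coefficients in (\ref{rs}).

Let $\varrho$ be the completely multiplicative function whose value at $p$ is the largest modulus of a Satake parameter. Then $A(n,l)\ll m^\epsilon\varrho(m)$, and $\varrho(p)\le p^{15/34}$ by \cite{lrs}. Since the parameters are permuted by $\alpha\mapsto1/\ov\alpha$, at most two lie outside the unit circle, and so $\varrho(p)^2\ll1+|\lambda_\pi(p)|^2+|\lambda_{\wedge^2\pi}(p)|$. The automorphy of $\wedge^2\pi$ \cite{kim} and Rankin-Selberg theory now give
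\begin{align}
\label{ramavg} \sum_n\varrho(n)^2n^{-1-\epsilon}<\infty,\qquad \sum_l\varrho(l)^4l^{-32/17-\epsilon}<\infty.
\end{align}

\begin{lem}\label{local}
Let $\sigma$ be a cuspidal or Eisenstein newform on $\GL(2)$ whose level $q_\sigma$ divides $q'$, and regard its nebentypus $\chi$ as a character modulo $q'$. For $e\mid q'/q_\sigma$ and $d\ge1$ we have
\begin{align}
\sum_{n,l}A(en,dl)\lambda_\sigma(n)\chi(l)m^{-s}=L(s,\pi\times\sigma)E(s),
\end{align}
where $E(s)$ is a Dirichlet polynomial with length and coefficients $O((dq'/q_\sigma)^C)$.
\end{lem}
\proof
The Euler factors agree unless $p\mid abdq'/q_\sigma$. Put $x=p^{-s}$ and $p^j\|d$. If $p\mid q'$ then only the exponent $i$ of $n$ varies. Apart from boundedly many initial terms, (\ref{jt}) satisfies in $i$ the same linear recurrence as $h_i$. The Euler factor is therefore $L_p(s,\pi\times\sigma)$ times a polynomial in $x$ of bounded degree. If $p\nmid q'$ and $\sigma$ has Satake parameters $\beta_1,\beta_2$, the Euler factor is
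\begin{align}
\frac{H_1(\beta_1x)H_2(\beta_2x)-H_1(\beta_2x)H_2(\beta_1x)}{(\beta_1-\beta_2)x},
\end{align}
where $H_1(z)=\sum_{i\ge0}h_{i+j-1-\mu_1}z^i$ and $H_2(z)=\sum_{i\ge0}h_{i+j-\mu_2}z^i$. The same conclusion follows. For $p\nmid ab$ the degrees are absolutely bounded, and the coefficients are estimated trivially.
\endproof

\subsection{Exponential sums}

We call $\beta\in\R/\Z$ \emph{$(H,\delta)$-major} if it lies within $\delta$ of a fraction with denominator at most $H$. The first lemma combines Dirichlet's approximation theorem with classical estimates of Vinogradov \cite[Chapter 13]{iwakow}.

\begin{lem}\label{vino}
If $1\le H\le U^{2/5}$ and $\beta$ is not $(H,H/U)$-major, the mean of $e(p\beta)$ over the primes $U<p\le2U$ is $O(H^{-1/2}\log^5U)$. If $H,U,Y\ge1$ and $\beta$ is not $(H,H/UY)$-major, then
\begin{align}
\label{minsum} \sum_{1\le n\le U}\min(Y,\|n\beta\|^{-1})\ll UY\Big(\frac1H+\frac1U+\frac1Y\Big)\log(2UY).
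\end{align}
\end{lem}

\begin{lem}\label{bp}\cite[Theorem 1.1]{blopas}
Let $x$ and $y$ run over intervals of at most $U\le r$ integers. For any complex numbers $\alpha_x,\beta_y$,
\begin{align}
\sum_{(x,y,r)=1}\alpha_x\beta_yS(x,y;r)\ll\|\alpha\|\|\beta\|r^{1+\epsilon}\Big(\frac{U^{1/8}}{r^{3/32}}+\frac{U^{5/16}}{r^{3/16}}+\frac{U^{2/3}}{r^{7/18}}\Big).
\end{align}
\end{lem}

\subsection{Orthogonality of newforms}

Let $G=\SL(2,\R)$, $\Gamma=\SL(2,\Z)$, $n_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $t_y=\mathrm{diag}(y^{1/2},y^{-1/2})$ and $\Gamma_\infty=\{n_x:x\in\Z\}$. For $g=n_xt_y\kappa$ we use the measure $y^{-2}dx\,dy\,d\kappa$, where $\mathrm{SO}(2)$ has mass one. Vectors are rows, and $e_0=(0,1)$. Let $\delta(g)$ be the length of the shortest non-zero vector of the lattice $\Z^2g$. Fix a fundamental domain for $\Gamma\backslash G$ on which $\|g\|\ll1/\delta(g)$, and let $\cD_R$ be its part with $\delta(g)\ge1/R$.

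Let $W(m,g)$ be a smooth function on $(0,\infty)\times G$ with $W(m,n_xg)=e(x)W(m,g)$. Each non-zero $v\in\Z^2$ is uniquely of the form $le_0\gamma$ with $l\ge1$ and $\gamma\in\Gamma_\infty\backslash\Gamma$. We set $F(g,0)=0$ and
\begin{align}
\label{Fdef} F(g,v)=\sum_{n\ge1}\frac{A(n,l)}{nl}W(nl^2,t_n\gamma g),
\end{align}
so that $F(\gamma g,v)=F(g,v\gamma)$ for $\gamma\in\Gamma$. For $M\ge1$ and $R\ge2$, we say that $F\in\cF(M,R)$ if $W$ vanishes unless both $m/M$ and $|e_0g|$ lie in $[1/R,R]$, and its derivatives of order $j\ge0$, in $\log m$ and under right translation of $g$, are $O_j(R^{2j})$. We always put $X=\sqrt M$. Then $F$ is supported on $X/R^2\le|vg|\le R^2X$.

Polynomial losses in $R$ will be harmless. The notation $U\lesssim V$ means $U\ll R^C(MQq)^\epsilon V$, with whichever of $M$, $Q$ and the modulus $q$ are present. We write $\|F\|_g$ for the $\ell^2$-norm of $F(g,\cdot)$, and $\widehat F(g,\theta)=\sum_vF(g,v)e(v\cdot\theta)$. Finally we define
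\begin{align}
\langle F_1,F_2\rangle_q=\int_{\Gamma\backslash G}\ \sum_{v_1\equiv v_2\bmod q}F_1(g,v_1)\ov{F_2(g,v_2)}\,dg,
\end{align}
and let $\langle F_1,F_2\rangle$ denote the part with $v_1=v_2$. Unfolding and (\ref{ramavg}) show that
\begin{align}
\label{norm} \langle F,F\rangle\lesssim\sum_{m\le RM}|A(n,l)|^2m^{-1}\lesssim1 .
\end{align}

For any integer $q\ge1$, let $\Phi(g,u)=\sum_{v\equiv u\bmod q}F(g,v)$ be the periodization of $F$. Thus $\langle F,F\rangle_q=\int\sum_u|\Phi(g,u)|^2dg$. The orbits of $\Gamma$ on $(\Z/q\Z)^2$ are represented by the vectors $(0,d)$ with $d\mid q$, and the stabilizers are the groups $\Gamma_1(q')$ with $q'=q/d$. We have $\Phi(g,(0,d))=\varphi(q')^{-1}\sum_{\chi\bmod q'}\Phi_\chi(g)$, where
\begin{align}
\label{poincare} \Phi_\chi(g)=\sum_{n,l}\frac{A(n,dl)\ov\chi(l)}{ndl}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q')}\ov\chi(\gamma)W(d^2m,t_n\gamma g).
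\end{align}
Hence the orbit of $(0,d)$ contributes $\varphi(q')^{-1}\sum_\chi\|\Phi_\chi\|^2$ to $\langle F,F\rangle_q$, the norms being taken on $\Gamma_0(q')\backslash G$.

\begin{lem}\label{ortho}
Let $\phi(g)=(4\pi)^{(k-1)/2}\Gamma(k-1)^{-1/2}j(g,i)^{-k}e(g\cdot i)$. For $i=1,2$ let $F_i$ be given by (\ref{Fdef}) with coefficients $A=A_i$, possibly twisted, and with $W=V_i(m)\phi(g)$, where $V_i$ has compact support. Put $c_i(n,l)=A_i(n,l)V_i(m)m^{-1/2}$. Then for odd primes $q$,
\begin{align}
\E_q\big[c_1[f]\ov{c_2[f]}\big]=\langle F_1,F_2\rangle_q,\qquad \sum_{n,l}c_1(n,l)\ov{c_2(n,l)}=\langle F_1,F_2\rangle.
\end{align}
\end{lem}
\proof
The functions $n^{-1/2}\phi(t_ng)$ are orthonormal on $\Gamma_\infty\backslash G$, which gives the second identity. As $k$ is odd, $F_i$ is odd in $v$, and the class $u=0$ contributes nothing to the first. For $d=1$, the function (\ref{poincare}) vanishes if $\chi$ is even, and is a combination of holomorphic Poincar\'e series if $\chi$ is odd. Unfolding and Parseval's identity give
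\begin{align}
\langle\Phi_{1,\chi},\Phi_{2,\chi}\rangle=2\sum_{\chi_f=\chi}\omega_f\,c_1[\ov f]\,\ov{c_2[\ov f]},
\end{align}
where $\ov f$ is the dual newform and the factor $2$ comes from $-1\in\Gamma_0(q)$. Now sum over $\chi$.
\endproof

\subsection{Sums of Fourier coefficients}

We need three estimates for $F\in\cF(M,R)$. The first says that lattices with a short vector carry no more than their share of its mass.

\begin{lem}\label{cusp}
For all $\delta>0$ and all integers $q\ge1$,
\begin{align}
\label{cuspmass} \int_{\delta(g)\le\delta}\|F\|_g^2\,dg\lesssim\delta^2\qquad\text{and}\qquad \langle|F|,|F|\rangle_q\lesssim1+\frac M{q^2}.
\end{align}
\end{lem}
\proof
The lattice $\Z^2g$ has $O(1+y/\delta(g)+y^2)$ vectors of length at most $y$. Taking $y=2R^2X/q$, we see that the second bound follows from the first. For the first we may assume $\delta<R^{-2}$, by (\ref{norm}).

Unfold the sum over $\gamma$, write $g=n_xt_y\kappa$ and put $Y=M/l^2$. Then $n/Y\in[1/R,R]$ and $yY\in[R^{-3},R^3]$. The condition $\delta(g)\le\delta$ means that $|c(x+iy)-u|\le\delta\sqrt y$ for some coprime $c,u$. With $Z=\delta R^2\sqrt Y$, this forces $1\le|c|\le Z$ and $|x-u/c|\le Z/|c|Y$. In view of (\ref{ramavg}), it suffices to prove that
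\begin{align}
\label{arcs} \sum_{c\le Z}\ \summ_{u\bmod c}\int_{|\xi|\le Z/cY}\Big|\sum_n\frac{A(n,l)}{\sqrt n}V\Big(\frac nY\Big)e\Big(\frac{nu}{c}+n\xi\Big)\Big|^2d\xi\lesssim\varrho(l)^4\frac{Z^2}{Y}
\end{align}
for $V$ supported on $[1/R,R]$ with derivatives bounded polynomially in $R$.

For any $b_n$ supported on $n/Y\in[1/R,R]$ and any $T\ge1$ we have
\begin{align}
\int_{|\xi|\le T/Y}\Big|\sum_nb_ne(n\xi)\Big|^2d\xi\lesssim\frac1Y\int_\R\Big|\sum_nb_nn^{it}\Big|^2\Big(1+\frac{|t|}T\Big)^{-4}dt.
\end{align}
This form of Gallagher's lemma follows on smoothing the left side, opening the square and taking the Fourier transform of the kernel in $\log n$ and $\log n'$. We apply it with $T=Z/c$. Next we fix $c_0=(n,c)$ and expand $e(nu/c)$ in characters $\psi$ modulo $c/c_0$. If $\psi$ is induced by $\psi^*$ of conductor $c_2$, write $c=c_0c_1c_2$, and note that $|\tau(\psi)|^2\le c_2$. For $\Re(s)\ge\thalf$, the series $\sum_nA(c_0n,l)\psi(n)n^{-s}$ equals $L(s,\pi\otimes\psi^*)$ times a holomorphic factor of size $O((cl)^\epsilon\varrho(c_0l^2))$. So, after summing over $u$ and using Mellin inversion, the left side of (\ref{arcs}) is
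\begin{align}
\lesssim\frac{\varrho(l)^4}{Y}\sum_{c_0c_1c_2\le Z}\frac{\varrho(c_0)^2}{c_1}\summ_{\psi\bmod c_2}\int_\R|L(\thalf+it,\pi\otimes\psi)|^2\Big(1+\frac{c_0c_1c_2|t|}{Z}\Big)^{-4}dt.
\end{align}
By the approximate functional equation and the hybrid large sieve, the second moment over $c_2\le U$ and $|t|\le T$ is $O((UT)^{2+\epsilon})$. The sum over $c_2$ is therefore $O((Z/c_0c_1)^{2+\epsilon})$, and (\ref{arcs}) follows.
\endproof

The second estimate improves on (\ref{cuspmass}) for moduli smaller than $X$. Suppose that $q=rp$ with $p\nmid r$ prime. For a function $\Phi$ on $(\Z/q\Z)^2$, let $\Pi\Phi(u)$ be $\Phi(u)$ minus the mean of $\Phi(tu)$ over the units $t\equiv1\bmod r$.

\begin{lem}\label{spectral}
Let $r\le R$, let $\xi\in\R^2$ with $|\xi|\le R/X$, and let $\Phi$ be the periodization of $F(g,v)e(v\cdot\xi)$ modulo $q$. Then
\begin{align}
\label{small} \int_{\cD_R}\sum_u|\Phi(g,u)|^2dg&\lesssim X^{-4}&&\text{if }q=r,\\
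\label{large} \int_{\cD_R}\sum_u|\Pi\Phi(g,u)|^2dg&\lesssim1&&\text{if $q=rp$ with $p>R$ prime.}
\end{align}
\end{lem}
\proof
For $g\in\cD_R$, Fourier inversion writes $e(v\cdot\xi)$ on the support of $F$ as an integral of $e(vg\cdot\zeta/X)$ over $\zeta\in\R^2$. The weight is $\lesssim1$ and decays rapidly for $|\zeta|>R^C$, uniformly in $g$. Each such factor can be absorbed into $W$. So we may assume $\xi=0$ and integrate over all of $\Gamma\backslash G$. By Mellin inversion we may also assume that $W(m,g)=V(m/M)W_0(g)$. It remains to bound $\varphi(q')^{-1}\sum_\chi\|\Phi_\chi\|^2$. The effect of $\Pi$ is to keep only those $\chi$ whose conductor is divisible by $p$.

We use the spectral decomposition of $L^2(\Gamma_0(q')\backslash G,\chi)$. Constant functions are orthogonal to $\Phi_\chi$. For each cuspidal or Eisenstein representation $\sigma$ of conductor $q_\sigma\mid q'$, let $\psi$ run over an orthonormal basis of the vectors of level $q_\sigma$ in $\sigma$, of all weights. The $n$-th Fourier coefficient of $\psi$ is $\lambda_\sigma(n)n^{-1/2}W_\psi(t_ng)$ for $n\ge1$. An orthonormal basis at level $q'$ consists of combinations of the functions $\psi(t_eg)$, for $e\mid q'/q_\sigma$, with coefficients $O((q'/q_\sigma)^C)$; see \cite{hum}, \cite{schyen} and \cite{young}. In both of our cases $dq'/q_\sigma$ divides $r$.

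Let $\nu$ be the spectral measure on the $\sigma$ of a given conductor, multiplied by
\begin{align}
\frac1{\varphi(q_\sigma)}\sum_\psi\Big|\int_{\Gamma_\infty\backslash G}W_0\ov{W_\psi}\,dg\Big|^2.
\end{align}
On unfolding (\ref{poincare}), we are left with $\lesssim1$ integrals $\int|S(\sigma)|^2d\nu$, where
\begin{align}
\label{Ssigma} S(\sigma)=\sum_{n,l}A(en,dl)\ov{\lambda_\sigma(n)\chi(l)}\,m^{-1/2}V(ed^2m/M).
\end{align}

The same unfolding can be read backwards. Take the untwisted coefficients, the modulus $q_\sigma$, and the weight $V'(m/M')W_0(g)$ with any length $M'\ge1$ and any smooth $V'$. Bessel's inequality and Lemma \ref{cusp} give
\begin{align}
\label{bessel} \int\Big|\sum_m\frac{\lambda_{\pi\times\ov\sigma}(m)}{\sqrt m}V'\Big(\frac m{M'}\Big)\Big|^2(1+|t_\sigma|)^{j}d\nu\lesssim M'^\epsilon\Big(1+\frac{M'}{q_\sigma^2}\Big)
\end{align}
for $j=0$, where $t_\sigma$ is the spectral parameter. Applying powers of the Casimir operator to $W_0$ extends this to any fixed $j$. Taking $M'=1$, and then using the approximate functional equation, we deduce that
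\begin{align}
\label{moment} \int(1+|t_\sigma|)^jd\nu\lesssim1,\qquad\int|L(\thalf+it,\pi\times\ov\sigma)|^2(1+|t_\sigma|)^jd\nu\lesssim(1+|t|)^C.
\end{align}
Indeed, the approximate functional equation bounds $|L(\thalf+it,\pi\times\ov\sigma)|$ by sums as in (\ref{bessel}) over dyadic $M'$, with weights $(q_\sigma M')^\epsilon(1+M'/q_\sigma^2)^{-2}$ and polynomial losses in $t$ and $t_\sigma$. Its test function should be chosen to cancel any poles of the gamma factors lying more than $\epsilon/2$ to the right of the critical line.

By Lemma \ref{local}, $S(\sigma)$ is the integral over a vertical line of
\begin{align}
\widetilde V(s)(M/ed^2)^sL(\thalf+s,\pi\times\ov\sigma)E(\thalf+s).
\end{align}
This function is entire, since $\pi$ is cuspidal on $\GL(4)$. On the line $\Re(s)=0$, the second bound in (\ref{moment}) gives (\ref{large}). If $q=r$ we move to $\Re(s)=-2$. There the $L$-function is $O((r(1+|t_\sigma|+|s|))^C)$ by its functional equation, and the first bound in (\ref{moment}) gives (\ref{small}).
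\endproof

A \emph{tube} of size $R$ is a set $\{\theta\in\R^2/\Z^2:\|h\cdot\theta-\beta_0\|\le R/X\}$, where $\beta_0\in\R$ and $h\in\Z^2$ is primitive with $|h|\le R$. The third estimate says that $\widehat F$ does not concentrate on any tube.

\begin{lem}\label{tube}
For every tube $\mathcal T$ of size $R$,
\begin{align}
\int_{\cD_R}\int_{\mathcal T}|\widehat F(g,\theta)|^2d\theta\,dg\lesssim X^{-\eta}.
\end{align}
\end{lem}
\proof
Let $Z$ be a small fixed power of $X$. By (\ref{norm}) we may assume that $R$ is at most a small power of $Z$. Complete $h$ to a basis $h',h$ of $\Z^2$ with $|h'|\le R$, and use the coordinates $\alpha=h'\cdot\theta$ and $\beta=h\cdot\theta$. For fixed $g$ and $\beta$ put
\begin{align}
I(c)=\sum_{d\in\Z}F(g,ch'+dh)e(d\beta),
\end{align}
so that $\widehat I(\alpha)=\widehat F(g,\theta)$. This function is supported on $|c|\le ZX/2$. Let $\E_p$ denote the mean over the primes $X/Z<p\le2X/Z$. For any weights $\vartheta(p)$,
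\begin{align}
\label{sample} \E_p\,\vartheta(p)\sum_{c\equiv c'\bmod p}I(c)\ov{I(c')}=\int_0^1|\widehat I(\alpha)|^2\sum_{|j|\le Z^2}\E_p\,\vartheta(p)e(pj\alpha)\,d\alpha.
\end{align}

{\bf Case I:} $\beta_0=b/r$ with $r\le R$. Take $Z=X^{\eta_1}$ and $\vartheta=1$. By Lemma \ref{vino} with $H=Z^6$, the $j$-sum in (\ref{sample}) is $1+o(1)$ unless $\alpha$ is $(Z^8,Z^7/X)$-major. In that case $\theta$ lies within $Z^9/X$ of a rational point with denominator at most $Z^9$. Then (\ref{small}), with $Z^9$ in place of $R$, gives $\int_{\cD_R}|\widehat I(\alpha)|^2dg\ll X^{-1}$ if $\eta_1$ is small. Thus, after integration over $\cD_R$, the right side of (\ref{sample}) is $(1+o(1))\int\|I\|^2dg+O(1)$.

The inner sum on the left side is
\begin{align}
\label{four} \ll\frac1p\ \summ_{\psi\bmod p}\Big|\sum_cI(c)\psi(c)\Big|^2+|\widehat I(0)|^2+|I(0)|^2+Z^2\sum_{p\mid c,\ c\ne0}|I(c)|^2.
\end{align}
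Let $\Phi$ be the periodization of $F(g,v)e(d(\beta-\beta_0))$ modulo $rp$. The functions $\psi(c)e(bd/r)$ on $(\Z/rp\Z)^2$ are orthogonal, have norm at most $rp$, and are fixed by $\Pi$. So the first term in (\ref{four}) is at most $r^2p\sum_u|\Pi\Phi|^2$, and its integral is $\lesssim X/Z$ by (\ref{large}). The second term was bounded above. The third involves $\lesssim X$ vectors $v=\pm lh$, all with $l\gg X/R^4$. By Cauchy's inequality, unfolding and (\ref{ramavg}), its integral is $\lesssim X^{15/17}$. The mean over $p$ of the last term is $o(\|I\|^2)$, since each $c\neq 0$ is divisible by at most one of our primes.

Hence $\int_{\cD_R}\|I\|^2dg\lesssim X/Z$. Integrating over $\beta$ gives the bound $\lesssim X^{-\eta_1}$.

{\bf Case II:} $\beta_0$ is arbitrary. Take $Z=X^{\eta_2}$ with $\eta_2$ much smaller than $\eta_1$. Fix a smooth $\Psi\ge0$ of mass one supported on $[-1,1]$, and take
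\begin{align}
\vartheta(p)=Z\sum_{b\in\Z}\Psi(Z(p\beta-b))=\sum_{i\in\Z}\widehat\Psi(i/Z)e(ip\beta).
\end{align}
The terms with $|i|>Z^2$ are negligible. Call $\theta$ exceptional if $j\alpha+i\beta$ is $(Z^8,Z^9/X)$-major for some $(i,j)\ne(0,0)$ with $|i|,|j|\le Z^2$. The $j$-sum in (\ref{sample}) is always $O(Z^3)$, and by Lemma \ref{vino} it is $1+o(1)$ unless $\theta$ is exceptional. The exceptional set is covered by $O(Z^C)$ tubes of size $Z^C$ of the kind treated in Case I. It therefore contributes $O(Z^CX^{-\eta_1})$, which is acceptable.

In particular we may discard those $\beta$ which are exceptional with $j=0$. For the others, $\E_p\vartheta(p)\ll1$, and $\vartheta(p)\ne0$ implies that $|\beta-b/p|\le1/X$ for some $b$ prime to $p$. Let $\Phi$ be the periodization of $F(g,v)e(d(\beta-b/p))$ modulo $p$, and put $\widehat\Phi(a,b)=\sum_{c,d\bmod p}\Phi(g,ch'+dh)e((ac+bd)/p)$. The Fourier transform of $\Phi-\Pi\Phi$ is invariant under scaling, so it has the same mass on each line with $b\ne0$. Hence
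\begin{align}
\sum_{c\equiv c'\bmod p}I(c)\ov{I(c')}=\frac1p\sum_{a\bmod p}|\widehat\Phi(a,b)|^2\ll p\sum_u|\Pi\Phi|^2+\sum_u|\Phi|^2.
\end{align}
By (\ref{large}) and (\ref{cuspmass}), the integral of this over $\cD_R$ is $\lesssim X/Z+Z^2$. Integrating over $\beta$ completes the proof.
\endproof

\section{Proof of Theorem \ref{mainthm}}

Fix two twists $P_1,P_2$. We evaluate the mean value in (\ref{thmline}) with the extra factor $P_1\ov{P_2}$. By Lemma \ref{afe}, it equals
\begin{align}
\label{twohalves} \E_q[Y_fP_1\ov{P_2}]+\omega\,\ov{\E_q[Y_fP_2\ov{P_1}]},
\end{align}
and by symmetry it is enough to study the first term. We remove the absolute values in (\ref{thmline}) by inserting arbitrary weights $w(q)$, supported on the primes in $(Q,2Q]$, with $|w(q)|\le1/Q$.

Apply smooth dyadic partitions of unity to $m_1$ and $m_2$, move the integral in $Y_f$ to $\Re(s)=\epsilon$, and truncate it at $|s|\le Q^\epsilon$. The factor $q^{4s}$ is absorbed into $w(q)$ at a cost of $Q^\epsilon$. We arrive at the sums
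\begin{align}
\label{piece} \sum_qw(q)\E_q\big[S_1P_1\ov{S_2P_2}\big],\qquad S_i=\sum_m\frac{a_i(m)}{\sqrt m}V_i\Big(\frac m{M_i}\Big),
\end{align}
where $M_1M_2\le Q^{4+\epsilon}$ and $V_i$ is supported on $[1/2,2]$ with $V_i^{(j)}\ll Q^{j\epsilon}$. If $M_1,M_2\le Q^{8/3}$, we evaluate (\ref{piece}) as it stands. Otherwise we shorten the longer sum by the functional equation, at the price of a root number.

\subsection{Terms with no root number}

We begin with the off-diagonal terms.

\begin{lem}\label{offdiag}
Let $F_i\in\cF(M_i,R)$, where $M_1,M_2\le RQ^{8/3}$ and $M_1M_2\le RQ^4$. Then
\begin{align}
\label{off} \sum_qw(q)\big(\langle F_1,F_2\rangle_q-\langle F_1,F_2\rangle\big)\lesssim Q^{-\eta}.
\end{align}
\end{lem}
\proof
Put $X_i=\sqrt{M_i}$, and assume by symmetry that $X_2\le X_1$. Then $X_2\lesssim Q$. For $h\in\Z^2$ let $T_hF_2(g,v)=\sum_q\ov{w(q)}F_2(g,v-qh)$. The left side of (\ref{off}) is the integral over $g$ of
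\begin{align}
\sum_{h\ne0}\sum_vF_1(g,v)\ov{T_hF_2(g,v)}.
\end{align}
Write $h=jh_0$ with $h_0$ primitive and $j\ge1$. Let $\mathcal O(g)$ be the part with $J\le j<2J$ and $B\le|h_0g|<2B$, for dyadic $J\ge1$ and $B>0$. It vanishes unless $JB\lesssim X_1/Q$ and $\delta(g)<2B$. In particular
\begin{align}
\Delta:=JBX_2/Q\lesssim1.
\end{align}

A symmetric convex set of area $y$ contains $O(1+y)$ primitive vectors of a unimodular lattice. So the number $\mathcal N$ of vectors $h_0$ is $O(1+B^2)$. Moreover, if $v\ne0$ and $T_hF_2(g,v)\ne0$, then $h_0g$ lies within $R^2X_2/QJ$ of the line through $vg$, and hence in a symmetric convex set of area $\lesssim1$. Thus each $v$ occurs for $\lesssim J$ vectors $h$, and Cauchy's inequality gives
\begin{align}
\label{cs} |\mathcal O(g)|^2\lesssim\|F_1\|_g^2\,\Sigma,\qquad\Sigma=J\sum_h\|T_hF_2\|_g^2 .
\end{align}

Split the range of $q$ into intervals of length $U=\lceil R^2X_2/JB\rceil$. The corresponding parts of $T_hF_2$ have supports with bounded overlap, so
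\begin{align}
\label{short} \|T_hF_2\|_g^2\ll\int|\widehat F_2(g,\theta)|^2\sum_{|t|<U}r(t)e(th\cdot\theta)\,d\theta,
\end{align}
where $r(t)\ll1/Q$ and the trigonometric polynomial is non-negative. Trivially, then,
\begin{align}
\label{triv} \Sigma\ll\frac{J^2\mathcal NU}Q\|F_2\|_g^2\lesssim(1+B^{-2})(Q^{-1/3}+\Delta)\|F_2\|_g^2 .
\end{align}

Let $1\le K\le H\le Q^{1/10}$ be parameters. By (\ref{cs}), (\ref{triv}) and Lemma \ref{cusp}, the lattices with $\delta(g)<1/K$ contribute $\lesssim(1+1/B)\min(B,1/K)^2$. This sums over $J$ and $B$ to $\lesssim1/K$. In the same way the terms with $\Delta\le1/K$ contribute $\lesssim K^{-1/2}$. So we may assume that $g\in\cD_K$, $B\ge1/2K$ and $\Delta>1/K$.

For the moment we let $\lesssim$ absorb powers of $K$ as well. Then
\begin{align}
1/X_2\lesssim Q^{-2/3},\qquad 1/U\lesssim Q^{-1/3},\qquad J^2(1+B^2)U/Q\lesssim1 .
\end{align}
We claim that $\Sigma\ll\int|\widehat F_2|^2\mathfrak m(\theta)d\theta$, where $\mathfrak m\lesssim H^4$ everywhere, and $\mathfrak m\lesssim1/H$ outside $\lesssim H^C$ tubes of size $\lesssim H^C$ which do not depend on $g$. Note that $h_0$ has Euclidean length $O(KB)$. There are three cases.

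{\bf Case I:} $B>H$. By positivity in (\ref{short}), we may sum over all $h_0=(x,y)$ with $|x|,|y|\le Y$, where $Y\asymp KB$, and insert a Fej\'er weight in $x$. We may therefore take
\begin{align}
\mathfrak m(\theta)=\frac{JY}Q\sum_{|t|<U}\ \sum_{J\le j<2J}\min(Y,\|tj\theta_1\|^{-1}).
\end{align}
This is always $\lesssim1$. The term $t=0$ is $\lesssim1/U$. By the divisor bound and (\ref{minsum}), the rest is $\lesssim1/H$ unless $\theta_1$ is $(H,H/X_2)$-major.

{\bf Case II:} $B\le H<J$. We insert a Fej\'er weight in $j$ instead, and take
\begin{align}
\mathfrak m(\theta)=\frac JQ\sum_{h_0}\sum_{|t|<U}\min(J,\|th_0\cdot\theta\|^{-1}).
\end{align}
This is always $\lesssim1$, and by (\ref{minsum}) it is $\lesssim1/H$ unless some $h_0\cdot\theta$ is $(H,H^2/X_2)$-major.

{\bf Case III:} $B,J\le H$. Put $\widehat w(\beta)=\sum_q\ov{w(q)}e(q\beta)$. By Parseval's identity we may take $\mathfrak m(\theta)=J\sum_h|\widehat w(h\cdot\theta)|^2$, a sum over $O(H^3)$ vectors $h$. By the large sieve, $|\widehat w|\le H^{-3}$ outside $O(H^6)$ intervals of length $1/Q\lesssim1/X_2$. This proves the claim.

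By Lemma \ref{tube}, we now have $\int_{\cD_K}\Sigma\,dg\lesssim1/H+H^CQ^{-\eta}$. Displaying the powers of $K$ again, we find that (\ref{off}) is
\begin{align}
\lesssim K^{-1/2}+K^C(H^{-1/2}+H^CQ^{-\eta}).
\end{align}
We choose $H$ to be a small power of $Q$, and $K$ to be a small power of $H$.
\endproof

By (\ref{twisted}), each $S_iP_i$ is of the form $c_i[f]$ in Lemma \ref{ortho}. The function $\phi$ there is not compactly supported modulo $\Gamma_\infty$, but it satisfies $\phi(g)\ll|e_0g|^{-k}\exp(-2\pi|e_0g|^{-2})$. A dyadic partition in $|e_0g|$ therefore writes $F_i$ as a sum over $j\ge0$ of $2^{-jk}$ times members of $\cF(M_i,2^jQ^\epsilon)$. As the loss in Lemma \ref{offdiag} is a fixed power of $R$, the sums over $j$ converge for $k\ge k_0$. So for $M_1,M_2\le Q^{8/3}$, the sum (\ref{piece}) equals
\begin{align}
\label{diag} \sum_qw(q)\sum_{n,l}c_1(n,l)\ov{c_2(n,l)}+O(Q^{-\eta}).
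\end{align}

We next collect the diagonal terms. Let $t_{i,p}$ be the Satake matrix of $\pi_i$ at $p$. For $x\in\mathrm U(2)$, let $P_{i,p}(x)$ be the factor of $P_i$ at $p$, evaluated at the Satake matrix $x$. Put
\begin{align}
\label{Dtw} D_{P_1,P_2}(s)=\prod_p\int_{\mathrm U(2)}\frac{P_{1,p}(x)\ov{P_{2,p}(x)}\,dx}{\det(1-p^{-s/2}t_{1,p}\otimes x)\det(1-p^{-s/2}\,\ov{t_{2,p}}\otimes\ov x)},
\end{align}
where $dx$ is the Haar probability measure. By the orthogonality of Schur polynomials, $D_{1,1}=D$.

\begin{lem}\label{main}
The total contribution of the diagonal terms to $\E_q[Y_fP_1\ov{P_2}]$ is
\begin{align}
\label{residue} \mathop{\mathrm{Res}}_{s=0}\ D_{P_1,P_2}(1+2s)\,q^{4s}e^{s^2}\frac{\gamma(s)}{s\gamma(0)}+O(Q^{-1/10}).
\end{align}
\end{lem}
\proof
The diagonal in (\ref{diag}) is empty unless $M_1\asymp M_2$, so we may sum it over all $M_1$ and $M_2$. By (\ref{twisted}) and the orthogonality of Schur polynomials, the result is the integral of the function in (\ref{residue}) over $\Re(s)=\epsilon$, up to a negligible error.

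At a prime not occurring in the twists, the Euler factor of $L(s,\pi_1\times\widetilde\pi_2)$ is a sum over partitions, and that of (\ref{Dtw}) is the part of this sum coming from partitions with at most two rows. For $\Re(s)\ge19/20$, their quotient is therefore $1+O((\varrho_1(p)\varrho_2(p))^3p^{-57/20})$. By (\ref{ramavg}) and the bound $\varrho_i(p)\le p^{15/34}$, the product of these quotients converges absolutely. The remaining factors are holomorphic in the same region. Thus $D_{P_1,P_2}(s)$ is $L(s,\pi_1\times\widetilde\pi_2)$ times an absolutely convergent product, and we may move the contour to $\Re(s)=-1/40$.
\endproof

For $P_1=P_2=1$, inserting (\ref{residue}) in (\ref{twohalves}) gives $\mathcal M(q)$. When $\pi_1=\pi_2$ all the Euler factors are positive at $s=1$, so that $\rho>0$.

\subsection{Terms with a root number}

Suppose now that $M_1>Q^{8/3}$, the case of large $M_2$ being symmetric. Then $M_2\le Q^{4/3+\epsilon}$. By Mellin inversion and the functional equation, $S_1$ is, up to a negligible error, an integral of total mass $O(Q^\epsilon)$ of expressions
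\begin{align}
\varepsilon_f^4\,q^{-4it}\sum_{m\le Q^{4/3+\epsilon}}\ov{a_1(m)}\,m^{-1/2+it}.
\end{align}
We conjugate (\ref{piece}), use $\ov{\lambda_f(a)}=\ov{\chi_f(a)}\lambda_f(a)$ in $P_1$, and multiply out by the Hecke relations. The summand becomes $\ov{\varepsilon_f}^{\,4}\,\ov{\chi_f(c_0)}\,c[f]$, where $c_0$ is fixed and $c(n,l)$ is supported on $m\le Q^{8/3+\epsilon}$. By the divisor bound and (\ref{ramavg}), $\|c\|\ll Q^\epsilon$. The next lemma therefore completes the proof of Theorem \ref{mainthm}.

\begin{lem}\label{root}
Let $N=Q^{11/4}$ and $u_f=\ov{\varepsilon_f}^{\,4}\,\ov{\chi_f(c_0)}$. For any array $c(n,l)$ supported on $m\le N$,
\begin{align}
\sum_qw(q)\E_q\big[u_f\,c[f]\big]\ll Q^{-\eta}\|c\|.
\end{align}
\end{lem}
\proof
Fix a smooth, compactly supported $V\ge0$ equal to $1$ on $[0,1]$. By Cauchy's inequality it suffices to bound by $Q^{-\eta}$ the sum
\begin{align}
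\label{dual} \sum_{q,q'}w(q)\ov{w(q')}\,\E_q\E_{q'}\big[u_f\ov{u_{f'}}\,\Omega(f,f')\big],
\end{align}
where, with $\chi=\chi_f$ and $\chi'=\chi_{f'}$,
\begin{align}
\Omega(f,f')=\sum_{n,l}\lambda_f(n)\ov{\lambda_{f'}(n)}\chi(l)\ov{\chi'(l)}V(m/N).
\end{align}
If $\chi\ne\chi'$, the underlying Dirichlet series is exactly $L(s,f\times\ov{f'})$. It is entire, with conductor $\mathcal C=q^3$ if $q=q'$ and $\mathcal C=(qq')^2$ otherwise. Its trivial zero at $s=0$ cancels the pole of the Mellin transform of $V$, so the functional equation gives
\begin{align}
\label{rsfe} \Omega(f,f')=\varepsilon(f\times\ov{f'})\frac N{\sqrt{\mathcal C}}\sum_{n,l}\ov{\lambda_f(n)}\lambda_{f'}(n)\ov{\chi(l)}\chi'(l)V^*\Big(\frac{mN}{\mathcal C}\Big).
\end{align}
Here $V^*$ depends only on $V$ and $k$. It decays rapidly at infinity, and its Mellin transform decays rapidly on $\Re(s)=\epsilon$.

{\bf Case I:} $q=q'$. The pairs with $f=f'$ have total weight $O(q^{-2+\epsilon})$, and $\Omega\ll Nq^\epsilon$ for them. The other pairs with $\chi=\chi'$ have total weight $O(q^{-1})$. For these the Dirichlet series is an entire $L$-function of conductor $q^2$, multiplied by $1-zq^{-s}$ with $|z|=1$. Moving to $\Re(s)=-\epsilon$ gives $\Omega\ll q^{1+\epsilon}$.

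For $\chi\ne\chi'$ we use (\ref{rsfe}), where $m\le Q^{1/4+\epsilon}$. At $q$, each of $f,f'$ is induced from one ramified and one unramified character. Hence $\varepsilon(f\times\ov{f'})=q^{-1/2}\tau(\chi\ov{\chi'})z_fz'_{f'}$ with $|z_f|=|z'_{f'}|=1$. The matrix $(\tau(\chi\ov{\chi'}))_{\chi\ne\chi'}$ has norm $O(q)$. Also (\ref{pet}) and duality show that
\begin{align}
\sum_{n\le Q^{1/4+\epsilon}}\Big|\sum_{\chi_f=\chi}\omega_fy_f\lambda_f(n)\Big|^2\ll1
\end{align}
whenever $|y_f|\le1$. Summing trivially over $l$, we see that these pairs give $O(Nq^{-2}Q^{1/8+\epsilon})=O(Q^{7/8+\epsilon})$. Since $\sum|w(q)|^2\ll1/Q$, the terms with $q=q'$ contribute $O(Q^{-1/8+\epsilon})$ to (\ref{dual}).

{\bf Case II:} $q\ne q'$. Up to a constant, $\varepsilon(f\times\ov{f'})=\varepsilon_f^2\,\ov{\varepsilon_{f'}}^{\,2}\chi(q')\ov{\chi'(q)}$. Put $N'=Q^{5/4}$ and separate the variables in $V^*$ by Mellin inversion. It remains to bound
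\begin{align}
\label{bil} \frac{Q^\epsilon}{N'}\sum_{nl^2\le N'Q^\epsilon}\Big|\sum_{q\ne q'}w_1(q)w_2(q')U_q(q')\ov{U_{q'}(q)}\Big|,
\end{align}
where $w_1,w_2$ are weights like $w$, independent of $n$ and $l$, and
\begin{align}
U_q(x)=q\,\E_q\big[\ov{\varepsilon_f}^{\,2}\,\ov{\lambda_f(n)}\chi(x)\ov{\chi(c_0l)}\big].
\end{align}
The fourth power of the root number has become a square, and this can be evaluated. Indeed $\ov{\varepsilon_f}^{\,2}$ is a constant multiple of $\ov{\tau(\chi)}^2\lambda_f(q^2)/q$, and for $q\nmid c$ we have
\begin{align}
S_\chi(n,q^2;qc)=\tau(\chi)\ov{\chi(n)}\chi(c)S(n,1;c).
\end{align}
Put $\kappa=1/1000$. For $k\ge k_0$, the terms of (\ref{pet}) with $c>Q^{5/8+\kappa}$ are $O(Q^{-20})$ in total. Let $r=c_0ln$. On averaging over the odd characters $\chi$ we find, up to a constant factor and an error $O(Q^{-10})$, that $U_q(x)$ vanishes if $q\mid r$, and otherwise equals
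\begin{align}
\label{Uq} \sum_{c\le Q^{5/8+\kappa}}b_c\sin\Big(\frac{2\pi xc\ov r}q\Big),\qquad b_c=\frac{S(n,1;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt n}c\Big).
\end{align}
Weil's bound gives $\|b\|\ll Q^\epsilon$. So the mean square of $U_q(x)$ over $x$ modulo $q$ is $O(Q^\epsilon)$, and the same bound holds for the inner sum in (\ref{bil}). The terms with $n\le N'Q^{-2\kappa}$ thus contribute $O(Q^{-\kappa+\epsilon})$, and we may assume that $N'Q^{-2\kappa}<r\ll N'Q^\epsilon$.

We now use the reciprocity $\ov r/q\equiv-\ov q/r+1/qr\bmod 1$. Dropping $1/qr$ changes (\ref{Uq}) at $x=q'$ by $O(Q^{-1/4})$, which is acceptable by the mean square bound. Restoring the terms $q=q'$ then costs $O(Q^{-1/3})$. The inner sum in (\ref{bil}) becomes
\begin{align}
\label{Z} \sum_{(qq',r)=1}w_1(q)w_2(q')K(q'\ov q)=\sum_{\psi\bmod r}\widehat K(\psi)W_1(\ov\psi)W_2(\psi),
\end{align}
where $W_i(\psi)=\sum_qw_i(q)\psi(q)$, $\widehat K(\psi)=\varphi(r)^{-1}\summ_{y\bmod r}K(y)\ov\psi(y)$, and
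\begin{align}
K(y)=\sum_{c,c'}b_cb_{c'}\sin\Big(\frac{2\pi cy}r\Big)\sin\Big(\frac{2\pi c'\ov y}r\Big).
\end{align}
Cauchy's inequality and Parseval's identity give
\begin{align}
\label{Kbounds} \widehat K(\psi)\ll Q^\epsilon,\qquad\sum_{\psi\bmod r}|\widehat K(\psi)|^2\ll Q^{5/8+\kappa+\epsilon}.
\end{align}
Replacing $\psi$ by the primitive character which induces it changes $W_i(\psi)$ by $O(1/Q)$. This is harmless, as we shall only use the bound $|W_1W_2|\le|W_1|^2+|W_2|^2$. Let $d$ be the conductor of $\psi$. A given $d$ divides $r$ for $O(N'Q^\epsilon/d)$ pairs $(n,l)$, and the large sieve gives
\begin{align}
\label{ls} \sum_{d\le y}\ \summ_{\psi\bmod d}|W_i(\psi)|^{2j}\ll1+y^2Q^{-j}\qquad(j=1,2).
\end{align}
By (\ref{ls}) with $j=1$, the conductors $Q^\kappa<d\le Q^{3/4}$ contribute $O(Q^{-\kappa+\epsilon})$ to (\ref{bil}). By Cauchy's inequality, the second bound in (\ref{Kbounds}) and (\ref{ls}) with $j=2$, the conductors $d>Q^{3/4}$ contribute
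\begin{align}
\ll Q^\epsilon\big(Q^{5/8+\kappa}Q^{-3/4}\big)^{1/2}\ll Q^{-1/20}.
\end{align}

There remain at most $Q^{2\kappa}$ characters with $d\le Q^\kappa$. For these we express $\ov\psi$ in additive characters modulo $d$, and get
\begin{align}
\widehat K(\psi)\ll\frac{\sqrt d}{\varphi(r)}\max_{j,\pm,\pm}\Big|\sum_{c,c'}b_cb_{c'}S(\pm c+jr/d,\pm c';r)\Big|.
\end{align}
Let $e$ be the greatest common divisor of the three arguments of the Kloosterman sum. Dividing them by $e$ produces a factor $\varphi(r)/\varphi(r/e)\le e$. Since $e\mid c'$, the new modulus satisfies $r/e\ge Q^{1/2}$, and the new variables lie in intervals of length $O((r/e)^{1/2}Q^{2\kappa})$. By Lemma \ref{bp}, each $e\mid r$ contributes
\begin{align}
\ll e\,(r/e)^{31/32}Q^{2\kappa}\ll rQ^{-1/64+2\kappa}
\end{align}
to the sum over $c$ and $c'$. So these characters contribute $O(Q^{-1/64+5\kappa})$ to (\ref{Z}), and the lemma follows.
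\endproof

\subsection{Proof of Corollary \ref{maincor}}

If $\pi_1=\pi_2$, then $\mathcal M(q)\to\infty$ and the corollary follows from Theorem \ref{mainthm}. Suppose that $\pi_1\ne\pi_2$. We have proved (\ref{thmline}) with the extra factor $P_1\ov{P_2}$ and the constant main term
\begin{align}
\label{twmain} D_{P_1,P_2}(1)+\omega\ov{D_{P_2,P_1}(1)}.
\end{align}
It suffices to find twists for which this is non-zero.

Let $S$ be a finite set of primes, containing a prime $p_0$ at which the Satake parameters of $\pi_1$ and $\pi_2$ differ. Let $D^S$ be $D$ with the Euler factors in $S$ removed. We have $L(1,\pi_1\times\widetilde\pi_2)\ne0$ by Shahidi \cite{shahidi}, so the proof of Lemma \ref{main} shows that $D^S(1)\ne0$ once $S$ is large enough. For $x=(x_p)\in\mathrm U(2)^S$ put
\begin{align}
L_i(x)=\prod_{p\in S}\det(1-p^{-1/2}t_{i,p}\otimes x_p)^{-1},\qquad\Theta(x)=D^S(1)L_1(x)\ov{L_2(x)}.
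\end{align}
For twists supported on $S$, (\ref{twmain}) is the integral of $P_1\ov{P_2}(\Theta+\omega\ov\Theta)$ over $\mathrm U(2)^S$. Every irreducible character of this group has the form $P_1\ov{P_2}$. So if (\ref{twmain}) always vanished, the class function $\Theta+\omega\ov\Theta$ would be zero, and $L_1/L_2$ would take all its values on a line.

Now fix $x_p$ for $p\ne p_0$ and take $x_{p_0}=\mathrm{diag}(z,1)$. Then
\begin{align}
\frac{\det(1-p_0^{-1/2}z\,t_{2,p_0})}{\det(1-p_0^{-1/2}z\,t_{1,p_0})}
\end{align}
is holomorphic on the closed unit disc and maps the unit circle into a line. It is therefore constant, contrary to the choice of $p_0$. \qed

\end{document}
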